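\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumitem,cite}
\usepackage[margin=2.7cm]{geometry}
\setenumerate{leftmargin=*,label=\textup{(\arabic*)}}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ub}{\bar{u}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[Ghosts among mirrors]{Ghosts among mirrors --- Well generated groups of involutive reflections admit simple quasi-lisse $N=2$ vertex algebras}
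\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bonetti, Meneghelli and Rastelli conjectured that every complex reflection group $\Gamma\subset GL(\h)$ of rank $r$ labels a simple, strongly finitely generated $N=2$ vertex operator superalgebra, which lives inside $r$ copies of the $\beta\gamma bc$ ghosts and has associated variety $(\h\oplus\h^*)/\Gamma$. We construct this algebra, as a kernel of screening operators, whenever $\Gamma$ is generated by $r$ reflections of order two. We prove that it is simple, strongly finitely generated and quasi-lisse, that it has the predicted central charge and chiral and antichiral rings, and that $(\h\oplus\h^*)/\Gamma$ maps bijectively onto its associated variety as the normalisation. The proof is uniform and reduces the existence problem to rank two. In particular it covers $H_3$, $H_4$ and the exceptional groups $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$, $G_{34}$, whose quotient singularities have no symplectic resolution.
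\end{abstract}

\maketitle

\section{Introduction}

Every four-dimensional $\mathcal N=2$ superconformal field theory determines a vertex algebra \cite{BLL}, whose associated variety is expected to be the Higgs branch \cite{BR}. Such algebras should therefore be quasi-lisse \cite{AK}, meaning that the associated variety has finitely many symplectic leaves. The correspondence predicts many more vertex algebras than anyone has been able to construct. When the theory has no Lagrangian, one usually has to solve the Jacobi identities by computer, and this gives little access to simplicity or to the associated variety.

A striking set of predictions is due to Bonetti, Meneghelli and Rastelli \cite{BMR}. Let $\Gamma\subset GL(\h)$ be a complex reflection group with degrees $d_1,\dots,d_r$. They conjectured that the rank $r$ $\beta\gamma bc$ system contains a simple, strongly finitely generated extension of the $N=2$ superconformal algebra at central charge $-3\sum_i(2d_i-1)$, with one chiral and one antichiral generator for each $d_i$, and with associated variety $(\h\oplus\h^*)/\Gamma$. They gave explicit fields for the cyclic and dihedral groups, the Coxeter groups of rank three and $G(3,1,2)$. The case $\Gamma=\ZZ_2$ is a theorem of Adamovi\'c \cite{Ada}. For symmetric groups, Arakawa, Kuwabara and M\"oller \cite{AKM} used the Hilbert scheme to obtain an algebra with the right associated variety and free field realisation, leaving its simplicity open. For Weyl groups there is also the BRST cohomology of \cite{BLL}. It is graded unitary, and so simple, by work of Beem and Garner \cite{BG}, and its strong generation in type $A$ is the subject of recent work of He \cite{He}. Related finiteness results have been obtained for other gauge theories \cite{ADS} and for finite orbifolds \cite{Rie}. These constructions require a symplectic resolution, a gauge group or an orbifold description. We know of no earlier construction for $H_4$ or for any of the non-real exceptional groups.

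This paper treats all groups of rank $r$ that are generated by $r$ reflections of order two. The irreducible ones are the Coxeter groups, the groups $G(m,m,n)$ and five further exceptional groups. Of most interest are the following.
\[
\begin{array}{c|ccccccc}
\Gamma & H_3 & H_4 & G_{24} & G_{27} & G_{29} & G_{33} & G_{34}\\ \hline
c & -99 & -372 & -135 & -279 & -252 & -285 & -774
\end{array}
\]
Four of them, namely $G_{24}$, $G_{29}$, $G_{33}$ and $G_{34}$, are crystallographic, and are proposed in \cite{BMR} as labels of unknown $\mathcal N=3$ theories. We define an algebra $\W_\Gamma$ by screening operators and prove that it has all the properties listed above, with one qualification. We show that $(\h\oplus\h^*)/\Gamma$ is the normalisation of the associated variety and that the normalisation map is bijective, but we do not prove in general that the associated variety is normal.

There are two difficulties. The first is to show that the kernel of the screening operators is large enough. It is cut out by one condition for each mirror, much like the quasi-invariants of Chalykh and Veselov \cite{CV}, and it is not clear that any antichiral field satisfies all the conditions at once. Using microlocalisation in the manner of \cite{AKMal}, we show that the obstruction is confined to parabolic subgroups of rank two. For our groups these are dihedral, and an $\mathfrak{sl}_2$ symmetry removes it.

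The second difficulty is to show that the kernel is small enough to be strongly finitely generated. Here we use the central idea of Allen and Wood's study of the bosonic ghosts \cite[Section 5]{AW}. To control a fusion product, they observe that the high modes of $\beta$ and $\gamma$ act locally nilpotently on it, and deduce that it is built from a bounded range of spectral flows of lower bounded modules. We let the chiral and antichiral fields play the roles of $\beta$ and $\gamma$, and apply the argument to the ultrapower of the vacuum module. An infinite set of strong generators would produce a weak module with locally nilpotent high modes. We push this module through finitely many fractional spectral flow sectors until it acquires a lowest weight vector, which turns out to be impossible. The sectors are described by filtrations modelled on those of Moy and Prasad \cite{MP}.

Section \ref{sec:ghosts} defines $\W_\Gamma$, states the main theorem and introduces the symbols of fields. Section \ref{sec:low} analyses symbols in ranks one and two. The antichiral fields are constructed in Section \ref{sec:anti}, and simplicity is deduced in Section \ref{sec:simple}. Section \ref{sec:finite} proves strong finite generation and determines the associated variety. It relies on a general finiteness criterion, Theorem \ref{thm:criterion}, whose proof by local nilpotence occupies Appendix \ref{sec:app}.

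\section{Screened ghost algebras}\label{sec:ghosts}

This section sets up the algebras to be studied and the two tools used throughout, localisation and symbols. We write $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. For a vertex superalgebra $\V$ we put $R_\V=\V/C_2(\V)$, where $C_2(\V)$ is spanned by the vectors $a_{(-2)}b$. The associated variety $X_\V$ is the spectrum of $R_\V$ modulo its nilpotent elements.

\subsection{Reflection groups}

Let $\Gamma\subset GL(\h)$ be a finite group generated by reflections and let $r=\dim\h$. Write $\CC[\h]^\Gamma=\CC[u]=\CC[u_1,\dots,u_r]$, with $u_i$ homogeneous of degree $d_i$, and put $B=\h/\Gamma$. A \emph{parabolic subgroup} is the stabiliser $\Gamma_x$ of a point. It is generated by reflections \cite{Ste}, and its \emph{rank} is the codimension of its fixed space.

\begin{defn}
The group $\Gamma$ is \emph{locally dihedral} if all its reflections have order two and all its parabolic subgroups of rank two are real reflection groups.
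\end{defn}

This property passes to parabolic subgroups and to irreducible factors. It holds if $\Gamma$ is irreducible and generated by $r$ reflections of order two. Indeed, all reflections then have order two, every parabolic subgroup of rank $k$ is generated by $k$ reflections \cite[Lemma 2.7]{Bes}, and two involutions generate a dihedral group. From now on $\Gamma$ is locally dihedral.

For a mirror $H\subset\h$ let $s_H$ be the reflection and let $H^*\subset\h^*$ be its fixed hyperplane in the dual space. Let $\alpha_H$ and $\alpha_H^\vee$ be linear forms defining $H$ and $H^*$, let $\delta=\prod_H\alpha_H$, and let $\h^\reg$ be the complement of the mirrors. We denote by $Z_k\subset B$ the image of the points whose stabiliser has rank at least $k$. It is empty or of codimension $k$.

For a parabolic subgroup $P$, let $U_P\subset\h/P$ be the affine open set obtained by deleting the mirrors of the reflections outside $P$. The map $U_P\to B$ is \'etale. In particular, the differentials $\mathrm du_i(x)$ span $(\h^*)^{\Gamma_x}$.

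\subsection{The algebra and its superconformal structure}

Let $\Omega$ be generated by even fields $\beta_i,\gamma_i$ and odd fields $b_i,c_i$, $1\le i\le r$, whose singular operator product expansions are
\begin{equation}
\gamma_i(z)\beta_j(w)\sim\frac{\delta_{ij}}{z-w},\qquad b_i(z)c_j(w)\sim\frac{\delta_{ij}}{z-w}.
\end{equation}
It is a free $\CC[u]$-module, with $u_i$ acting as $(\beta_i)_{(-1)}$, and it is the chiral de Rham algebra of $B$. We recall from \cite{MSV} that for affine $U$, \'etale over $B$, the space $\Omega(U)=\CC[U]\otimes_{\CC[u]}\Omega$ is a vertex superalgebra. It does not depend on the choice of \'etale coordinates and is functorial for \'etale maps.

On $U^\reg=U\times_B\h^\reg$ we may also use linear coordinates $x^a$ on $\h$. The corresponding generators $x^a,y_a,\psi^a,\chi_a$ of $\Omega(U^\reg)$ obey the same relations as $\beta,\gamma,b,c$, and
\begin{equation}\label{eq:change}
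\beta_i=u_i(x),\qquad b_i=\sum_a\frac{\partial u_i}{\partial x^a}\psi^a,\qquad \chi_a=\sum_i\frac{\partial u_i}{\partial x^a}c_i .
\end{equation}

\begin{defn}
The \emph{screening operators} are $S^a=\operatorname{Res}_z\psi^a(z)\colon\Omega(U)\to\Omega(U^\reg)$. Their joint kernel is the vertex subalgebra $\W_\Gamma(U)$. We put $\W=\W_\Gamma=\W_\Gamma(B)$.
\end{defn}

For $\Gamma=\ZZ_2$ the screening operator is a multiple of $\operatorname{Res}_z\beta(z)^{-1/2}b(z)$, as in \cite{Ada}. For $U'$ \'etale over $\h$, let $\F(U')\subset\Omega(U')$ be the subalgebra generated by the functions and by $y_a,\psi^a,\partial\chi_a$. Since $S^a$ acts as $\partial/\partial\chi_a$, we have
\begin{equation}
\W_\Gamma(U)=\Omega(U)\cap\F(U^\reg).
\end{equation}

We use the following bigrading, in which $\partial$ has bidegree $(1,1)$.
\begin{equation}
\begin{array}{c|cccc|cccc}
&\beta_i&\gamma_i&b_i&c_i&x&y&\psi&\chi\\ \hline
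p&d_i&1-d_i&d_i&1-d_i&1&0&1&0\\
q&0&1&1&0&0&1&1&0
\end{array}
\end{equation}
The two halves of the table are consistent. Indeed, $q$ is the conformal weight of the chiral de Rham complex, and $p-q$ is the weight under dilations of $\h$ minus the degree as a differential form. The grading by $q$ is defined for every $U$, and a single subscript always refers to it. Consider the normally ordered fields
\begin{equation}
\begin{gathered}
G=\sum_i\gamma_ib_i,\qquad \widetilde G=\sum_i\bigl(d_i\beta_i\partial c_i+(d_i-1)\partial\beta_i\,c_i\bigr),\qquad J=\sum_i\bigl(d_i\beta_i\gamma_i+(d_i-1)b_ic_i\bigr),\\
T=\tfrac12\sum_i\bigl((2-d_i)\partial\beta_i\,\gamma_i-d_i\beta_i\partial\gamma_i+(1-d_i)\partial b_i\,c_i-(1+d_i)b_i\partial c_i\bigr).
\end{gathered}
\end{equation}
Up to normalisation, this is the $N=2$ structure on $\Omega$ used in \cite{BMR}. It has central charge $c=-3\sum_i(2d_i-1)$, the current $J$ is primary, $L_0=(p+q)/2$, $J_0=p-q$, and
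\begin{equation}\label{eq:GG}
G(z)\widetilde G(w)\sim\frac{-c/3}{(z-w)^3}+\frac{J(w)}{(z-w)^2}+\frac{\frac12\partial J(w)-T(w)}{z-w}.
\end{equation}

\begin{prop}\label{prop:N2}
The fields $\beta_i$, $b_i$, $G$, $\widetilde G$, $J$ and $T$ belong to $\W$.
\end{prop}
\begin{proof}
For $\beta_i$ and $b_i$ this follows from \eqref{eq:change}, which together with Euler's identity also gives $\widetilde G=\sum_ax^a\partial\chi_a$. We have $G(z)x^a(w)\sim\psi^a(w)/(z-w)$ and $G(z)G(w)\sim0$. Hence $G(z)\psi^a(w)\sim0$ and $S^aG=0$. The remaining fields appear in \eqref{eq:GG}.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a locally dihedral reflection group.
\begin{enumerate}
\item $\W$ is an $N=2$ vertex operator superalgebra of central charge $-3\sum_i(2d_i-1)$. The spaces $\W_{p,q}$ are finite dimensional and vanish unless $p,q\ge0$.
\item The chiral ring $\bigoplus_p\W_{p,0}$ is $\CC[\h]^\Gamma$, and the antichiral ring $\bigoplus_q\W_{0,q}$ is isomorphic to $\CC[\h^*]^\Gamma$.
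\item $\W$ is simple.
\item $\W$ is strongly finitely generated.
\item There is a finite bijective Poisson morphism $(\h\oplus\h^*)/\Gamma\to X_\W$, which is the normalisation of $X_\W$. The algebra $\W$ is quasi-lisse.
\end{enumerate}
\end{thm}

Parts (1) and (2) follow from Propositions \ref{prop:N2} and \ref{prop:hull} and Theorem \ref{thm:anti}. Part (3) is Theorem \ref{thm:simple}, and the last two parts are proved in Section \ref{sec:finite}.

\subsection{Localisation and symbols}

\begin{lem}\label{lem:local}\leavevmode
\begin{enumerate}
\item Each $\W_q$ is a finitely generated torsion-free $\CC[u]$-module, and $\W_\Gamma(U)=\CC[U]\otimes_{\CC[u]}\W$.
\item Sections of $\W$ over $B\setminus Z_2$ extend to $B$.
\item If $U\subset U_P$ is affine and open, then $\W_\Gamma(U)=\W_P(U)$. Also $\W_\Gamma(B\setminus Z_1)=\F(\h^\reg)^\Gamma$.
\item $\W_{\Gamma_1\times\Gamma_2}=\W_{\Gamma_1}\otimes\W_{\Gamma_2}$, and the trivial group gives $\F(\h)$.
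\end{enumerate}
\end{lem}
\begin{proof}
The field $\psi^a=\sum_i(\partial x^a/\partial u_i)\,b_i$ is built from modes of $\beta$ and $b$, so $S^a$ is $\CC[U]$-linear. Thus $\W_q$ is the kernel of a linear map from a free module of finite rank to a torsion-free module. This gives (1), by flatness, and (2). Part (3) holds because $\Omega(U)$ is independent of coordinates and $\Gamma$ preserves the span of the $S^a$. Part (4) is clear.
\end{proof}

As a vector space, $\F(U')$ is a polynomial superalgebra over $\CC[U']$. We assign a \emph{level} to its monomials by giving functions level $0$, the variables $\partial^kx$ and $\partial^ky$ level $2k$, and the variables $\partial^k\psi$ and $\partial^{k+1}\chi$ level $2k+1$. The level of a monomial is $2q$, minus twice the number of factors $\partial^ky$, minus the number of odd factors. In particular it is at most $2q$. If $a$ and $b$ have levels $\ell$ and $\ell'$, then the terms of $a_{(n)}b$ with $j$ Wick contractions have level
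\begin{equation}\label{eq:level}
\ell+\ell'-2n-2+2j,
\end{equation}
and $j\ge1$ when $n\ge0$.

Let $F^\ell$ be the span of the monomials of level at least $\ell$, and give $\W_\Gamma(U)$ the induced filtration. The \emph{symbol} of a vector is its non-zero part of least level. By \eqref{eq:level}, symbols multiply as elements of a supercommutative algebra. We put $\cO=\gr\F(\h)$. Its level $0$ part is $\CC[\h\oplus\h^*]$, and each level is free of finite rank over this ring.

Let $\sigma(a)$ denote the level $0$ part of $a$. Again by \eqref{eq:level}, $\sigma$ kills $C_2$ and induces a Poisson homomorphism, and an even $a_{(-1)}$ acts on symbols as multiplication by $\sigma(a)$.

On $\F(U^\reg)$ the operator $(\beta_i)_{(-1)}$ is multiplication by $u_i(x)$ plus a level-raising operator. All of these operators are built from modes of $x$, so they commute, and the level-raising ones are nilpotent at fixed $q$. As $U$ is \'etale over $B$, a function on $U$ acts through its Taylor expansion in the level-raising operators. It therefore preserves the filtration and multiplies symbols in the usual way. By flatness,
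\begin{equation}\label{eq:grbase}
\gr\W_\Gamma(U)=\CC[U]\otimes_{\CC[u]}\gr\W .
\end{equation}

\section{Ranks one and two}\label{sec:low}

Here we describe $\gr\W$ away from $Z_3$. The only ingredients are an $\mathfrak{sl}_2$ symmetry, present for real groups, and Adamovi\'c's theorem in rank one.

\begin{prop}\label{prop:sl2}
Suppose that $\Gamma$ is real and that the $x^a$ are orthonormal coordinates. Then $\W$ contains $J^+=\sum_a(x^a)^2$ and a vector $J^-$ of bidegree $(0,2)$ with $\sigma(J^-)=\sum_ay_a^2$. Hence $\gr\W$ is stable under the derivations
\begin{equation}
E^+=\sum_{a,k}\partial^kx^a\frac{\partial}{\partial(\partial^ky_a)},\qquad E^-=\sum_{a,k}\partial^ky_a\frac{\partial}{\partial(\partial^kx^a)} .
\end{equation}
\end{prop}
\begin{proof}
Consider $K=\sum_a\chi_a\partial\chi_a$, which is Dubrovin's Poisson structure on the orbit space \cite{Dub} written as a field. By \eqref{eq:change} it is a combination of the $c_i\partial c_j$ and the $c_ic_j$, whose coefficients are respectively invariant polynomials and invariant polynomial one-forms on $\h$. Such one-forms are regular on $B$ by Solomon's theorem \cite{Sol}, so $K\in\Omega$.

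The derivation $D=-\frac12K_{(0)}$ sends $\psi^a$ to $\partial\chi_a$ and kills $x$, $y$ and $\chi$. It therefore preserves $\Omega$, $\F(\h^\reg)$ and the level, and so acts on $\W$.

The field $G-\sum_ay_a\psi^a$ has regular operator products with $x$ and $\psi$, so it involves neither $y$ nor $\chi$. Being odd with $q=2$, it has level $3$. By \eqref{eq:level}, $J^-=G_{(1)}DG$ has level $0$ part $\sum_ay_a^2$. Finally, $J^\pm_{(0)}$ preserves the filtration and acts on symbols as $\mp2E^\pm$.
\end{proof}

\begin{thm}[Adamovi\'c \cite{Ada}]\label{thm:ada}
For $\Gamma=\ZZ_2$ acting on $\CC$, the kernel $\W$ of the screening operator is the simple small $N=4$ algebra at $c=-9$. In particular, it is strongly generated by $J^+$, $J$, $J^-$, $T$ and four odd fields of bidegrees $(2,1)$ and $(1,2)$.
\end{thm}

For a mirror $H$, let $\cG_H=\gr\W_{\langle s_H\rangle}$, where $\langle s_H\rangle$ acts on all of $\h$.

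\begin{lem}\label{lem:mirror}
We have $\CC[\h\oplus\h^*]^{s_H}\subset\cG_H\subset\cO^{s_H}$. The quotient $\cQ_H=\cO^{s_H}/\cG_H$ has the following properties.
\begin{enumerate}
\item It is free over $\CC[H\oplus H^*]$, and $\alpha_H^2$, $\alpha_H\alpha_H^\vee$ and $(\alpha_H^\vee)^2$ act nilpotently on each level.
\item An $s_H$-invariant polynomial that does not vanish identically on $H\oplus H^*$ acts injectively on it.
\end{enumerate}
In rank one, $\cG_H$ is stable under the group $SL_2$ generated by $E^\pm$.
\end{lem}
\begin{proof}
Suppose first that $\h=\CC$. Theorem \ref{thm:ada} gives $p\ge0$ on $\W$, so $E^-$, which lowers $p$, is locally nilpotent on $\gr\W$. On a symbol with a pole at $x=0$, however, $E^-$ raises the order of the pole by exactly one. Hence no symbol has a pole, and $\gr\W$ is an $SL_2$-stable subalgebra of $\cO^{s_H}$. It contains $x^2$, and therefore $xy$ and $y^2$.

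By Lemma \ref{lem:local}(3), every element of $\cQ_H$ is killed by a power of $x^2$. By symmetry the same holds for $y^2$, and so for $xy$. Each level is finitely generated over $\CC[x^2,xy,y^2]$, so these operators are nilpotent on it.

In general, Lemma \ref{lem:local}(4) shows that $\cG_H$ is the tensor product of the rank one algebra with the polynomial superalgebra in the $s_H$-invariant variables. This proves the inclusions and (1). For (2), such a polynomial differs from its restriction to $H\oplus H^*$ by a commuting locally nilpotent operator, and the restriction acts injectively.
\end{proof}

\begin{prop}\label{prop:hull}
The module of sections of $\gr\W$ over $B\setminus Z_2$ is
\begin{equation}
\cG=\cG(\Gamma)=\cO^\Gamma\cap\bigcap_H\cG_H .
\end{equation}
In particular $\gr\W\subset\cO^\Gamma$. The spaces $\W_{p,q}$ are finite dimensional and vanish unless $p,q\ge0$, we have $\W_0=\CC[u]$, and $\sigma$ is injective on the vectors with $p=0$.
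\end{prop}
\begin{proof}
The sections over $B\setminus Z_1$ form $\cO^\Gamma[\delta^{-2}]$. By \eqref{eq:grbase} and Lemma \ref{lem:local}(3), such a section extends over the image of $U_{\langle s_H\rangle}$ if and only if it lies in $\cG_H[(\alpha_H/\delta)^2]$. If this holds for all $H$, then the section has no poles, and it lies in every $\cG_H$ by Lemma \ref{lem:mirror}(2). The converse is clear. The other assertions are read off from $\cO^\Gamma$, because every variable of positive level has $p,q\ge1$.
\end{proof}

The algebra $\cG$ contains all of $\CC[\h\oplus\h^*]^\Gamma$, but its elements need not be symbols of global vectors. The next result controls the discrepancy in codimension two, and is the only place where the hypothesis on rank two subgroups is used. Let $I\subset\CC[\h^*]^\Gamma$ be the ideal of invariants that vanish on every intersection of two distinct hyperplanes $H^*$. For $g\in\CC[u]$, let $B_g$ be the open set where $g\ne0$.

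\begin{prop}\label{prop:ranktwo}
Let $g\in\CC[u]$ vanish on $Z_3$. Then $\gr\W(B_g)$ contains $\CC[\h^*]^\Gamma$, and for every $f\in I$,
\begin{equation}
\bigl(\gr\W(B_g)\bigr)[f^{-1}]=\cG[(gf)^{-1}].
\end{equation}
\end{prop}
\begin{proof}
The sets $U_P$ with $P$ of rank at most two form an \'etale cover of $B\setminus Z_3$. Taking sections over the complement of $Z_2$ commutes with flat base change. Hence $\gr\W\subset\cG$ pulls back to the restriction of $\gr\W_P\subset\cG(P)$ to $U_P$. It is enough to show that $\gr\W_P$ contains $\CC[\h^*]^P$, and that $f$ acts locally nilpotently on $\cG(P)/\gr\W_P$. This quotient vanishes if the rank is at most one, so let $P$ have rank two.

The group $P$ acts as a real reflection group on the plane complementary to $\h^P$. Apply Proposition \ref{prop:sl2} to this plane. Since $\gr\W_P\subset\cO$, the derivations $E^\pm$ integrate to an action of $SL_2$ on $\gr\W_P$. It is the restriction of a linear action on $\cO$ that commutes with $P$. For a mirror $H$ of $P$, the plane is the orthogonal sum of the two eigenlines of $s_H$, so the action also preserves $\cG_H$ by Lemma \ref{lem:mirror}. It therefore preserves $\cG(P)$.

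The Weyl element of $SL_2$ exchanges the variables $x$ and $y$ of the plane, up to sign. As $\gr\W_P$ contains the invariants in these $x$, it contains the invariants in these $y$. By Lemma \ref{lem:local}(4), it contains $\CC[\h^*]^P$. The quotient $\cG(P)/\gr\W_P$ is supported on $\h^P$ as a $\CC[\h]^P$-module, by Proposition \ref{prop:hull}. By the same symmetry it is supported on $(\h^*)^P$ as a $\CC[\h^*]^P$-module, and $f$ vanishes there.
\end{proof}

\section{Antichiral fields}\label{sec:anti}

The aim of this section is the following existence theorem.

\begin{thm}\label{thm:anti}
Every homogeneous $\ub\in\CC[\h^*]^\Gamma$ of degree $d$ is the symbol of a unique vector in $\W_{0,d}$.
\end{thm}

We first construct the vector after inverting an element of $I$, which removes the obstructions. Its uniqueness then shows that no inversion was needed.

\begin{lem}\label{lem:depth}
Let $0\ne f\in I$. Then $H^0(B\setminus Z_3,\cG[f^{-1}])=\cG[f^{-1}]$ and $H^1(B\setminus Z_3,\cG[f^{-1}])=0$.
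\end{lem}
\begin{proof}
Put $\cQ=(\bigoplus_H\cQ_H)^\Gamma$. We claim that
\begin{equation}\label{eq:ses}
0\longrightarrow\cG[f^{-1}]\longrightarrow\cO^\Gamma[f^{-1}]\longrightarrow\cQ[f^{-1}]\longrightarrow0
\end{equation}
is exact. Only surjectivity needs proof. Fix a level, and choose $N$ such that $(\alpha_H^\vee)^{2N}$ kills that level of $\cQ_H$ for all $H$. The forms $\alpha_H^\vee$ are pairwise comaximal in $\CC[\h^*][f^{-1}]$. This ring therefore contains elements $e_H$ that are congruent to $1$ modulo $(\alpha_H^\vee)^{2N}$ and to $0$ modulo $(\alpha_{H'}^\vee)^{2N}$ for $H'\ne H$. By averaging, we may assume that $\Gamma$ permutes them.

Represent an element of $\cQ[f^{-1}]$ by an equivariant family $a_H\in\cO^{s_H}[f^{-1}]$. Then $a=\sum_He_Ha_H$ is invariant. The difference $a-a_H$ is $s_H$-invariant and divisible by $(\alpha_H^\vee)^{2N}$, so it lies in $\cG_H[f^{-1}]$. This proves the claim.

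The module $\cO^\Gamma$ is free over $\CC[u]$, so its local cohomology along $Z_3$ vanishes in degrees at most two. By Lemma \ref{lem:mirror}(1), $\cQ_H$ is supported on $H$ and free over $\CC[H]$. The preimage of $Z_3$ has codimension at least two in $H$, so the local cohomology of $\cQ$ vanishes in degrees at most one. Inverting $f$ commutes with local cohomology. By \eqref{eq:ses}, that of $\cG[f^{-1}]$ vanishes in degrees at most two, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anti}]
Uniqueness is part of Proposition \ref{prop:hull}. If $Z_3$ is empty, existence is Proposition \ref{prop:ranktwo} with $g=1$. Otherwise choose finite sets of non-zero homogeneous generators $f_j$ of $I$, $g_i$ of the ideal of $Z_3$, and $h_k$ of the ideal of $Z_2$. Below, $f$ denotes a non-empty product of the $f_j$, and $g$ denotes a product of the $g_i$ and $h_k$ with at least one factor $g_i$. Fix $\ell>2d$ and put $L_g=\W(B_g)/F^\ell$. In degree $q=d$ this is just $\W(B_g)_d$. All associated graded spaces are now truncated to levels less than $\ell$.

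We begin by inverting $f$. By \eqref{eq:level} and the commutator formula, for even $a,a'\in\W(B_g)$ the operator $(\ad a_{(-1)})^ka'_{(-1)}$ raises the level by at least $2k$. It is therefore zero on $L_g$ for large $k$. Thus the powers of $a_{(-1)}$ form an Ore set in the algebra of operators generated by all the $a'_{(-1)}$. By Proposition \ref{prop:ranktwo}, there is an even bihomogeneous $a\in\W(B_g)$ with $\sigma(a)=f$. We call $\phi=a_{(-1)}$ a \emph{lift} of $f$. It is injective on $\gr L_g$.

Let $g_*$ be the product of all the $g_i$ and $h_k$, let $f_*$ be the product of all the $f_j$, and let $K$ be the Ore localisation of $L_{g_*}$ at a lift of $f_*$. It is bigraded and finitely filtered, and $\gr K=(\gr L_{g_*})[f_*^{-1}]$. It contains every $L_g$. Every lift $\phi$ of an $f$ acts invertibly on $\gr K$, and hence on $K$. For a lift over $B_g$, define
\begin{equation}
L(g,f)=\bigcup_{n\ge0}\phi^{-n}L_g\subset K,\qquad\text{so that}\qquad \gr L(g,f)=\cG[(gf)^{-1}]
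\end{equation}
by Proposition \ref{prop:ranktwo}. The Ore property shows that $L(g,f)$ is stable under $a'_{(-1)}$ for all even $a'\in\W(B_g)$. A lift of a multiple of $f$ acts locally nilpotently on $L(g,f)/L_g$, because it does so on the associated graded space. Hence $L(g,f)$ does not depend on $\phi$, and $L(g,f)\subset L(gg',ff')$.

Now fix $f$ and consider the filtered complex
\begin{equation}
\prod_iL(g_i,f)\longrightarrow\prod_{i<i'}L(g_ig_{i'},f)\longrightarrow\prod_{i<i'<i''}L(g_ig_{i'}g_{i''},f).
\end{equation}
Its associated graded complex is the beginning of a \v Cech complex of $\cG[f^{-1}]$ on $B\setminus Z_3$. By Lemma \ref{lem:depth} this is exact in the middle, so a cocycle of degree zero can be lifted one level at a time. Therefore
\begin{equation}
\gr\bigcap_iL(g_i,f)=\cG[f^{-1}].
\end{equation}
In particular, the intersection contains a vector $v_f$ of bidegree $(0,d)$ with symbol $\ub$. It is unique, since $\cG[f^{-1}]$ has no elements of positive level with $p=0$. Thus $v_f=v_{ff'}=v_{f'}$, and we may call this vector $v$.

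Finally let $g=g_ih_k$. Then $\gr L_g=\cG[g^{-1}]$ by Proposition \ref{prop:hull}. We claim that
\begin{equation}
\bigcap_j\cG[(gf_j)^{-1}]=\cG[g^{-1}].
\end{equation}
An element of the left side lies in $\cO^\Gamma[g^{-1}]$, because the $f_j$ cut out a set of codimension two. Its class in $\cQ_H[g^{-1}]$ is killed by a power of every $f_j$. Some $f_j$ is non-zero on $H^*$, so the class vanishes by Lemma \ref{lem:mirror}(2). This proves the claim.

Subtracting symbols one level at a time, we obtain $\bigcap_jL(g,f_j)=L_g$. Hence $v\in\W(B_g)_d$. These sets $B_g$ cover $B\setminus Z_2$, so $v\in\W$ by Lemma \ref{lem:local}(2).
\end{proof}

Vectors with $p=0$ have regular operator products with one another, because $p$ cannot be negative. Thus $\sigma$ identifies the antichiral ring with $\CC[\h^*]^\Gamma$. We fix homogeneous generators $\ub_1,\dots,\ub_r$ of degrees $d_1,\dots,d_r$ and use the same symbols for the corresponding vectors of $\W$.

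\section{Simplicity}\label{sec:simple}

We show in this section that the antichiral fields pair non-degenerately with the chiral ring, and that every non-zero ideal meets the chiral ring.

For $a\in\F(\h^\reg)_q$ put $o(a)=a_{(q-1)}$. This mode acts on $\F(\h^\reg)_0=\CC[\h^\reg]$ as a differential operator of order at most $q$, whose symbol of order $q$ is $\sigma(a)$. Odd fields act as zero. As in Zhu's theory \cite{Zhu}, the operators $o(a)$ for $a$ in a subalgebra lie in the algebra generated by those of its strong generators; see \eqref{eq:zhu}.

\begin{lem}\label{lem:zeromode}
For homogeneous $\ub\in\CC[\h^*]^\Gamma$ we have $o(\ub)=\delta^{-1}\circ\ub(\partial_x)\circ\delta$.
\end{lem}
\begin{proof}
We first show that $\delta\,o(a)\,\delta^{-1}$ has polynomial coefficients for all $a\in\W$. In rank one it suffices to check the generators in Theorem \ref{thm:ada}. We have $o(J^+)=x^2$ and $o(J)=2o(T)=x\partial_x$. The operator $o(J^-)$ is homogeneous and kills $1$, so it equals $\partial_x^2+\lambda x^{-1}\partial_x$ for some $\lambda$. Since $\W_{1,1}=\CC J$, a comparison of symbols gives $J^-_{(0)}J^+=4J$. Applying $J_{(1)}$ and using $J_{(1)}J=-3$, we find $-2J^-_{(1)}J^+=-12$. Hence $2+2\lambda=6$ and $o(J^-)=x^{-1}\partial_x^2\,x$, as required.

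In general, $\W$ lies in $\W_{\langle s_H\rangle}(U_{\langle s_H\rangle})$. This algebra is obtained from the tensor product of the rank one algebra and $\F(H)$ by inverting a function $g$ that does not vanish identically on $H$, and $o(g_{(-1)}a)=g\,o(a)$. So $\delta\,o(a)\,\delta^{-1}$ has no pole along any mirror.

For $a=\ub$ of degree $d$, this operator has degree $-d$, order at most $d$ and polynomial coefficients. It therefore has constant coefficients and is determined by its symbol.
\end{proof}

\begin{thm}\label{thm:simple}
The algebra $\W$ is simple and has a non-degenerate invariant bilinear form.
\end{thm}
\begin{proof}
An ideal is bigraded, because it is stable under $L_0$ and $J_0$. In a non-zero ideal choose a non-zero bihomogeneous vector $v$ with least $q$. It is killed by every mode that lowers $q$. By \eqref{eq:level}, its symbol $\bar v$ is killed by the single contraction parts of these modes.

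By Lemma \ref{lem:local}, $\W$ contains fields with symbols
\begin{equation}
u_i,\qquad \sum_a\frac{\partial u_i}{\partial x^a}\psi^a,\qquad \sum_aX_i^a\,\partial\chi_a,\qquad \sum_aX_i^a\,y_a,
\end{equation}
where $X_i=\delta^{2N}\partial/\partial u_i$ with $N$ large. Suppose that $\partial^ny$ is the highest derivative of $y$ occurring in $\bar v$. Then $(u_i)_{(n)}v=0$ gives $\sum_a(\partial u_i/\partial x^a)\,\partial\bar v/\partial(\partial^ny_a)=0$ for all $i$. This is impossible, as the Jacobian determinant is non-zero. Hence $\bar v$ does not involve $y$. In the same way, the other three families of fields successively exclude $\partial^n\chi$ for $n\ge1$, $\partial^n\psi$ for $n\ge0$, and $\partial^nx$ for $n\ge1$.

Thus $q=0$ and $v$ is a homogeneous invariant polynomial. Choose unitary coordinates, and let $v^*,\delta^*\in\CC[\h^*]$ be obtained from $v$ and $\delta$ by conjugating coefficients. By Lemma \ref{lem:zeromode} the ideal contains the constant $\delta^{-1}v^*(\partial_x)(\delta v)$. This is non-zero, because $(\delta^*v^*)(\partial_x)(\delta v)>0$. Hence $\W$ is simple.

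A simple vertex operator superalgebra of CFT type has a non-degenerate invariant form if $L_1$ kills its vectors of conformal weight one. See \cite{Li}, and \cite[Section 2.1]{BG} for half-integer weights. By Lemma \ref{lem:local}(4) we may assume that $\Gamma$ is irreducible and non-trivial. Then $\cO^\Gamma_{1,1}$ is one dimensional, so $\W_{1,1}=\CC J$, and $J$ is primary. The spaces $\W_{2,0}$ and $\W_{0,2}$ are killed by $L_1$ for reasons of degree.
\end{proof}

\section{Strong finite generation and the associated variety}\label{sec:finite}

We now prove the last two parts of Theorem \ref{thm:main} together, by induction on the rank. Localisation settles everything away from the origin of $B$, and the following criterion deals with the origin. It makes no reference to reflection groups. Its proof is given in Appendix \ref{sec:app}.

\begin{thm}\label{thm:criterion}
Let $\V=\bigoplus_{p,q\ge0}\V_{p,q}$ be a vertex operator superalgebra with $\V_{0,0}=\CC\mathbf 1$ and with an even vector $J\in\V_{1,1}$, such that $L_0=(p+q)/2$ and $J_0=p-q$ on $\V_{p,q}$. Assume the following.
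\begin{enumerate}
\item $\V$ has a non-degenerate invariant bilinear form.
\item The part with $q=0$ is a polynomial ring $\CC[u]$ on even generators $u_i\in\V_{d_i,0}$, $1\le i\le r$, with $r\ge1$. Each $\V_q=\bigoplus_p\V_{p,q}$ is finitely generated and torsion-free over $\CC[u]$, where $u_i$ acts as $(u_i)_{(-1)}$.
\item There are even vectors $\ub_i\in\V_{0,d_i}$ such that $(R_\V/(\ub_1,\dots,\ub_r))_q$ is finite dimensional for all sufficiently large $q$.
\end{enumerate}
Then $R_\V$ is a finitely generated module over the subalgebra generated by the $u_i$ and $\ub_i$. In particular, $\V$ is strongly finitely generated.
\end{thm}

\begin{prop}\label{prop:variety}
Suppose that $R_\W$ is finite over the subalgebra generated by the $u_i$ and $\ub_i$. Then the morphism $\rho\colon(\h\oplus\h^*)/\Gamma\to X_\W$ induced by $\sigma$ is finite and bijective, and $X_\W$ has finitely many symplectic leaves.
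\end{prop}
\begin{proof}
The morphism is finite because $\CC[\h\oplus\h^*]$ is finite over the same subalgebra. We also write $\rho$ for its composition with the quotient map. The Poisson brackets with $u_i$ and $\ub_i$ lower $q$ and $p$, respectively, so they exponentiate to Hamiltonian automorphisms of $X_\W$. Under $\rho$ these correspond to the moves
\begin{equation}\label{eq:moves}
(x,y)\mapsto(x,y+\eta),\quad \eta\in(\h^*)^{\Gamma_x},\qquad\qquad (x,y)\mapsto(x+\xi,y),\quad \xi\in\h^{\Gamma_y}.
\end{equation}
The moves connect any two points with the same stabiliser $P=\Gamma_x\cap\Gamma_y$. Indeed, a generic move of the first kind achieves $\Gamma_y=P$. Then $x$ can be moved to any point with $\Gamma_x=P$, after which $y$ can be moved anywhere in $(\h^*)^P$.

Let $Z$ be an irreducible component of $X_\W$. Let $\pi$ and $\bar\pi$ be the maps from $X_\W$ to $\h/\Gamma$ and $\h^*/\Gamma$ given by the $u_i$ and the $\ub_i$. By finiteness,
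\begin{equation}\label{eq:dimZ}
\dim Z\le\dim\pi(Z)+\dim\bar\pi(Z).
\end{equation}
Choose $x\in\h$ over $\pi(Z)$ whose stabiliser $P$ satisfies $\dim\h^P\ge\dim\pi(Z)$. The component $Z$ is stable under the scaling defined by $q$. Contracting a point of $Z$ that lies over $x$ shows that $\rho(x,0)\in Z$. As $Z$ is also stable under the Hamiltonian automorphisms, it contains $\rho(\h^P\oplus(\h^*)^P)$. Hence $Z\cap\operatorname{im}\rho$ has dimension at least $2\dim\pi(Z)$. The scaling defined by $p$ gives the lower bound $2\dim\bar\pi(Z)$ in the same way. By \eqref{eq:dimZ}, $Z\subset\operatorname{im}\rho$. Thus $\rho$ is surjective. Since the moves have finitely many orbits, there are finitely many leaves.

Suppose that $\rho(x,y)=\rho(x',y')$. Applying $\pi$, we may assume that $x'=x$. Applying \eqref{eq:moves} and then $\bar\pi$, we see that $y+\eta$ and $y'+\eta$ are conjugate for every $\eta\in(\h^*)^{\Gamma_x}$. As a vector space is irreducible, a single $w\in\Gamma$ satisfies $w(y+\eta)=y'+\eta$ for all such $\eta$. Then $wy=y'$ and $w$ fixes $(\h^*)^{\Gamma_x}$ pointwise, so $w\in\Gamma_x$. Thus $\rho$ is injective on $\Gamma$-orbits.
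\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, parts (4) and (5)]
We prove by induction on $r$ that the hypothesis of Proposition \ref{prop:variety} holds. This suffices, because a finite bijective morphism from a normal variety is the normalisation. By Lemma \ref{lem:local}(4) we may assume that $\Gamma$ is irreducible and non-trivial. Conditions (1) and (2) of Theorem \ref{thm:criterion} hold by Theorem \ref{thm:simple}, Proposition \ref{prop:hull} and Lemma \ref{lem:local}(1). It remains to verify condition (3).

Let $P$ be a proper parabolic subgroup. By induction, $R_{\W_P}$ is finitely generated and every point of its spectrum comes from $\h\oplus\h^*$ through $\sigma$. The algebra $R'=R_{\W_P(U_P)}$ is a quotient of a localisation of $R_{\W_P}$ at one element, so it has the same properties. It contains the classes of $\ub_1,\dots,\ub_r$. These vanish simultaneously only where $y=0$, and there all elements with $q>0$ vanish. Hence the elements of $R'/(\ub_1,\dots,\ub_r)$ with $q>0$ are nilpotent, and this finitely generated algebra vanishes for $q>q_0$. We take one $q_0$ that works for all $P$. The vanishing persists when $U_P$ is replaced by a principal open subset.

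Let $\m\subset\CC[u]$ be the maximal ideal of a point other than the origin. Choose a proper $P$ and a principal open set $U\subset U_P$ with exactly one point over $\m$, and put $\W'=\W_\Gamma(U)$. By Lemma \ref{lem:local}(1),
\begin{equation}\label{eq:dense}
\W/\m^n\W\cong\W'/\m^n\W'\qquad\text{for all }n .
\end{equation}
Any $q+1$ commutators with the operators $(u_i)_{(-1)}$ annihilate the modes of a vector in $\W'_q$. These modes therefore map $\m^{n+q}\W'$ into $\m^n\W'$. By skew-symmetry, the products of $\W'$ are $\m$-adically continuous in both arguments at fixed $q$.

Now let $a\in\W_q$ with $q>q_0$. In $\W'$ it is a sum of vectors $e_{(-2)}e'$ and $(\ub_i)_{(-1)}e''$. Using \eqref{eq:dense}, approximate $e,e',e''$ by vectors of $\W$ modulo a high power of $\m$. The error lies in $\W\cap\m\W'=\m\W$. Thus the finitely generated $\CC[u]$-module $(R_\W/(\ub_1,\dots,\ub_r))_q$ has zero fibre at $\m$. It is supported at the origin, and so is finite dimensional.
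\end{proof}

\begin{rmk}
The reduced ring of $R_\W$ is $\sigma(\W)$, a Poisson subalgebra of $\CC[\h\oplus\h^*]^\Gamma$ that contains $\CC[\h]^\Gamma$ and $\CC[\h^*]^\Gamma$. The conjecture of \cite{BMR} asserts that it is the whole invariant ring. This follows from Theorem \ref{thm:main} whenever the two smaller rings generate the invariant ring as a Poisson algebra, as they do for the classical Weyl groups \cite{Wal}. We leave the general case open. Groups with reflections of higher order are not treated here.
\end{rmk}

\appendix

\section{Local nilpotence and strong finite generation -- Proof of Theorem \ref{thm:criterion}}\label{sec:app}

Throughout this appendix $\V$ satisfies the hypotheses of Theorem \ref{thm:criterion}. It is convenient to label modes by pole order, so we write $a[k]=a_{(k-1)}$. For $a\in\V_{p,q}$, the mode $a[k]$ shifts bidegrees by $(p-k,q-k)$. On any weak module,
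\begin{equation}\label{eq:comm}
\bigl[a[k],b[l]\bigr]=\sum_{j\ge1}\binom{k-1}{j-1}(a[j]b)[k+l-j],\qquad (\partial a)[k]=(1-k)\,a[k-1].
\end{equation}
If $m\ge0$ and $a[k]w=0$ for all $k>m$, then the Jacobi identity gives
\begin{equation}\label{eq:prod}
(a[0]b)[k]\,w=\sum_{j\ge0}a[m-j]\,b[k-m+j]\,w-\sum_{j\ge1}\binom mj(a[j]b)[k-j]\,w .
\end{equation}

\begin{lem}\label{lem:nilp}
If a mode $u_i[k]$ or $\ub_i[k]$ acts nilpotently on a vector of a weak module, then it acts locally nilpotently on the submodule generated by that vector.
\end{lem}
\begin{proof}
For $j\ge1$, the operator $u_i[j]$ lowers $q$ and $\ub_i[j]$ lowers $p$. By \eqref{eq:comm}, repeated commutators with the given mode therefore annihilate any mode of $\V$.
\end{proof}

Let $s,t\ge0$ be real numbers with $s+t\ge1$, and put $\|a\|=sp+tq$ for $a\in\V_{p,q}$. We call $a[k]$ \emph{high} if $k>\|a\|$. We put $o(a)=a[\|a\|]$ if $\|a\|$ is an integer, and $o(a)=0$ otherwise. For a weak module $\cM$, let $\cM^{s,t}$ be the subspace killed by all high modes. When $s+t=1$, these are the relaxed highest weight vectors of a fractional spectral flow sector.

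We have $\|a[j]b\|=\|a\|+\|b\|-j(s+t)$. By \eqref{eq:comm}, the commutator of $o(a)$ with a high mode is a sum of high modes, so $o(a)$ preserves $\cM^{s,t}$. By \eqref{eq:comm} and \eqref{eq:prod} with $m=\lfloor\|a\|\rfloor$, if $s+t>1$ then $o$ is an action of the supercommutative algebra $R_\V$ on $\cM^{s,t}$. On $\cM^{0,1}$ the same identities give, for $a\in\V_q$,
\begin{equation}\label{eq:zhu}
o(a)o(b)=o(a[0]b)+\sum_{j\ge1}\binom qj o(a[j]b),\qquad o(\partial a)=-q\,o(a).
\end{equation}

Let $d=\max_id_i$ and $\tau=1-1/d$. Fix $q_0\ge d$ such that condition (3) holds for $q>q_0$. Then for each $i$ and each $a\in\V_q$ with $q>q_0$, there is an $n$ with
\begin{equation}\label{eq:torsion}
u_i[0]^na\in C_2(\V)+\sum_j\ub_j[0]\V .
\end{equation}
Fix also a finite bihomogeneous generating set $E$ of the $\CC[u]$-module $\V_1\oplus\dots\oplus\V_{q_0}$. The next lemma converts local nilpotence of the modes of $u_i$ and $\ub_i$ into a bound on all fields.

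\begin{lem}\label{lem:key}
Let $0\le s<1$ and let $\cM$ be a non-zero weak module. Suppose that $u_i[k]$ is locally nilpotent whenever $k>sd_i$, and that $\ub_i[k]$ is locally nilpotent whenever $k\ge d_i$. Suppose also that, for some $i$, the number $sd_i$ is an integer and $\phi=u_i[sd_i]$ is injective. Then $\cM^{s,t}\ne0$ for $t=\max\{1-s,\tau\}$.
\end{lem}
\begin{proof}
First let $t\ge1-s$ be arbitrary. We claim that a vector $w$ killed by the high modes of $u_1,\dots,u_r$ and of $E$ lies in $\cM^{s,t}$.

Call a bihomogeneous $a$ \emph{good} if its high modes kill $w$. Derivatives of good vectors are good. By \eqref{eq:prod}, $a[0]b$ is good if $a$, $b$ and all $a[j]b$ with $j\ge1$ are good, and the latter have smaller $q$ than $a[0]b$. Induction on $q$ shows that all vectors with $q\le q_0$ are good. For $a$ with $q>q_0$, it shows that $u_i[0]^na$ is good, by \eqref{eq:torsion}.

It remains to see that $a$ is good if $u_i[0]a$ and all vectors of smaller $q$ are. Suppose not, and let $l>\|a\|$ be maximal with $a[l]w\ne0$. Then \eqref{eq:prod} for the product $u_i[0]a$, with $m=sd_i$ and $k=m+l$, gives $\phi\,a[l]w=0$. This contradicts injectivity and proves the claim.

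The modes of the $u_j$ commute, and only finitely many of their high modes act non-trivially on a given vector. Local nilpotence therefore provides a non-zero vector killed by all of them. Since $q\ge1$ on $E$, the claim puts this vector in $\cM^{s,t}$ for large $t$. The claim also shows that $\cM^{s,t}$ depends only on the integers $\lfloor\|a\|\rfloor$ for $a\in E$. Hence there is a least $t\ge\max\{1-s,\tau\}$ with $\cM^{s,t}\ne0$.

Suppose that this $t$ exceeds $\max\{1-s,\tau\}$. Then $R_\V$ acts on $\cM^{s,t}$, with $u_i$ acting injectively. Each $\ub_j$ acts locally nilpotently, because $td_j>d_j-1$. Applying \eqref{eq:torsion} to a high power of $a\in E$, we see that $o(a)$ is locally nilpotent. These finitely many operators supercommute, so they have a common non-zero null vector. By the claim, it lies in $\cM^{s,t-\varepsilon}$ for small $\varepsilon>0$. This contradicts the choice of $t$.
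\end{proof}

We next construct the module to which the lemma will be applied. Fix a non-principal ultrafilter on the natural numbers, and say that a statement holds for \emph{almost all} $\nu$ if it holds on a set of the ultrafilter. Consider sequences $v=(v_\nu)$ in $\V$, identified when they agree for almost all $\nu$, with modes acting termwise. Call $v$ \emph{smooth} if for each $a\in\V$ there is a $k_0$ such that, for almost all $\nu$, we have $a[k]v_\nu=0$ for all $k\ge k_0$. By \eqref{eq:comm}, modes preserve smoothness. On a smooth sequence the sums in the Jacobi identity truncate uniformly, so the smooth sequences form a weak $\V$-module.

\begin{defn}
A non-zero smooth sequence $v$ is \emph{heavy} if
\begin{enumerate}
\item each $v_\nu$ is bihomogeneous, and for every $N$ its degree $p_\nu$ exceeds $N$ for almost all $\nu$;
\item the modes $u_i[k]$ and $\ub_i[k]$ with $k\ge d_i$ act nilpotently on $v$.
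\end{enumerate}
\end{defn}

The module generated by a heavy sequence is bigraded by the shift in bidegree. By Lemma \ref{lem:nilp}, all its non-zero bihomogeneous vectors are heavy.

\begin{prop}\label{prop:heavy}
There are no heavy sequences.
\end{prop}
\begin{proof}
For a heavy $v$, let $N(v)$ be the finite set of pairs $(i,k)$ with $1\le k<d_i$ for which $u_i[k]$ is not nilpotent on $v$. Suppose that heavy sequences exist. Choose one with $|N(v)|$ least, and let $\cM$ be the module it generates.

Assume first that $N(v)$ is non-empty. Choose $(i,k)\in N(v)$ with $s=k/d_i$ greatest, and put $\phi=u_i[k]$. This operator is injective on $\cM$, since a non-zero bihomogeneous vector in its kernel would be heavy with a smaller set $N$. As $1-s\le\tau$, Lemma \ref{lem:key} gives a non-zero bihomogeneous $w\in\cM^{s,\tau}$.

The operator $\phi$ lowers $q$, so it is nilpotent on each $w_\nu$ separately. Let $n_\nu$ be maximal with $w'_\nu=\phi^{n_\nu}w_\nu\ne0$. Since $k<d_i$, this does not decrease $p_\nu$. For bihomogeneous $a\in\V$, the iterated commutators of $\phi$ with the high modes of $a$ are sums of high modes of the finitely many non-zero vectors
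\begin{equation}
u_i[j_1]\cdots u_i[j_n]\,a,\qquad n\ge0,\quad j_1,\dots,j_n\ge1 .
\end{equation}
For almost all $\nu$, all these high modes kill $w_\nu$, and so all high modes of $a$ kill $w'_\nu$. Thus $w'$ is smooth. It is killed by $u_j[l]$ and $\ub_j[l]$ for $l\ge d_j$, because $s,\tau<1$. So $w'$ is heavy. Every mode of a $u_j$ that is nilpotent on $v$ is nilpotent on $w$, and hence on $w'$ because it commutes with $\phi$. In addition $\phi w'=0$. This contradicts the minimality of $|N(v)|$.

Hence $N(v)$ is empty. The mode $u_1[0]$ is injective on $\V$, and therefore on $\cM$. Lemma \ref{lem:key} with $s=0$ gives a non-zero bihomogeneous $w\in\cM^{0,1}$. The operators $o(\ub_j)=\ub_j[d_j]$ commute and are locally nilpotent, so they generate a finite dimensional space $A$ from $w$.

Let $\CC[u]$ act on $o(\V)A$ through the $u_i[0]$, and let $N_0$ be the submodule generated by $A$ and $o(E)A$. It is finitely generated, and it contains $o(\V_q)A$ for $q\le q_0$. For $a\in\V_q$ with $q>q_0$, equations \eqref{eq:zhu} and \eqref{eq:torsion} show that $u_1[0]^no(a)A$ lies in $\sum_{q'<q}o(\V_{q'})A$. By induction, $o(\V)A/N_0$ is a torsion module. So $o(\V)A$ has finite rank over $\CC[u]$.

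By \eqref{eq:zhu}, $o(\V)$ is an algebra of operators on $\cM^{0,1}$. It contains $\Pi=L_0+\frac12J_0$, which acts on $w_\nu$ as its degree $p_\nu$. There is therefore a relation $\sum_kf_k\,\Pi^kw=0$, in which the $f_k\in\CC[u]$ are not all zero. This means that
\begin{equation}
\Bigl(\sum_kp_\nu^k\,f_k\Bigr)w_\nu=0
\end{equation}
for almost all $\nu$. The polynomial in brackets is non-zero once $p_\nu$ is large, and $\V$ is torsion-free. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $C=C_2(\V)+\sum_iu_i[0]\V+\sum_i\ub_i[0]\V$, and let $C^\perp$ be its orthogonal complement. For $a\in\V_{p,q}$, the adjoint of $a[k]$ is a linear combination of the modes $(L_1^ja)[p+q-k-j]$ with $j\ge0$. If $k>p+q$, these map $\V$ into $C_2(\V)$. The vectors $u_i$ and $\ub_i$ are killed by $L_1$, so the adjoints of $u_i[d_i]$ and $\ub_i[d_i]$ are multiples of $u_i[0]$ and $\ub_i[0]$. Hence $C^\perp$ is killed by $a[k]$ for $k>p+q$, and by $u_i[k]$ and $\ub_i[k]$ for $k\ge d_i$.

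A sequence of non-zero bihomogeneous vectors in $C^\perp$ with $p\to\infty$ would therefore be heavy. By Proposition \ref{prop:heavy}, $p$ is bounded on $C^\perp$. Since $L_0$ is self-adjoint and $J_0$ is skew-adjoint, the form pairs $\V_{p,q}$ with $\V_{q,p}$. So $q$ is bounded on $\V/C$, which is then finite dimensional by condition (2).

By the graded Nakayama lemma, $R_\V$ is finite over the subalgebra generated by the $u_i$ and $\ub_i$. Homogeneous lifts of algebra generators of $R_\V$ strongly generate $\V$, by induction on the conformal weight.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLL}
C~Beem, M~Lemos, P~Liendo, W~Peelaers, L~Rastelli, and B~van Rees.
Infinite chiral symmetry in four dimensions.
\emph{Comm. Math. Phys.}, 336:1359--1433, 2015. \textsf{arXiv:1312.5344}.

\bibitem{BR}
C~Beem and L~Rastelli.
Vertex operator algebras, Higgs branches, and modular differential equations.
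\emph{JHEP}, 08:114, 2018. \textsf{arXiv:1707.07679}.

\bibitem{AK}
T~Arakawa and K~Kawasetsu.
Quasi-lisse vertex algebras and modular linear differential equations.
\textsf{arXiv:1610.05865}.

\bibitem{BMR}
F~Bonetti, C~Meneghelli, and L~Rastelli.
VOAs labelled by complex reflection groups and $4d$ SCFTs.
\emph{JHEP}, 05:155, 2019. \textsf{arXiv:1810.03612}.

\bibitem{Ada}
D~Adamovi\'c.
A realization of certain modules for the $N=4$ superconformal algebra and the affine Lie algebra $A_2^{(1)}$.
\emph{Transform. Groups}, 21:299--327, 2016.

\bibitem{AKM}
T~Arakawa, T~Kuwabara, and S~M\"oller.
Hilbert schemes of points in the plane and quasi-lisse vertex algebras with $\mathcal N=4$ symmetry.
\textsf{arXiv:2309.17308}.

\bibitem{BG}
C~Beem and N~Garner.
On the semi-infinite cohomology of graded-unitary vertex algebras.
\textsf{arXiv:2509.10364}.

\bibitem{He}
Y~He.
Casimir multiplets suffice: strong generation in $\mathcal N=4$ $SU(N)$ SYM.
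\textsf{arXiv:2610.24594}.

\bibitem{ADS}
T~Arakawa, X~Dai, and B~Song.
Faithful localization of vertex algebra modules.
\textsf{arXiv:2610.34953}.

\bibitem{Rie}
A~Riesen.
Associated varieties of finite-group orbifolds.
\textsf{arXiv:2611.03611}.

\bibitem{CV}
O~Chalykh and A~Veselov.
Commutative rings of partial differential operators and Lie algebras.
\emph{Comm. Math. Phys.}, 126:597--611, 1990.

\bibitem{AKMal}
T~Arakawa, T~Kuwabara, and F~Malikov.
Localization of affine W-algebras.
\emph{Comm. Math. Phys.}, 335:143--182, 2015.

\bibitem{AW}
R~Allen and S~Wood.
Bosonic ghostbusting --- The bosonic ghost vertex algebra admits a logarithmic module category with rigid fusion.
\emph{Comm. Math. Phys.}, 390:959--1015, 2022. \textsf{arXiv:2001.05986}.

\bibitem{MP}
A~Moy and G~Prasad.
Unrefined minimal $K$-types for $p$-adic groups.
\emph{Invent. Math.}, 116:393--408, 1994.

\bibitem{Ste}
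R~Steinberg.
Differential equations invariant under finite reflection groups.
\emph{Trans. Amer. Math. Soc.}, 112:392--400, 1964.

\bibitem{Bes}
D~Bessis.
Finite complex reflection arrangements are $K(\pi,1)$.
\emph{Ann. of Math.}, 181:809--904, 2015.

\bibitem{MSV}
F~Malikov, V~Schechtman, and A~Vaintrob.
Chiral de Rham complex.
\emph{Comm. Math. Phys.}, 204:439--473, 1999. \textsf{arXiv:math/9803041}.

\bibitem{Dub}
B~Dubrovin.
Differential geometry of the space of orbits of a Coxeter group.
\textsf{arXiv:hep-th/9303152}.

\bibitem{Sol}
L~Solomon.
Invariants of finite reflection groups.
\emph{Nagoya Math. J.}, 22:57--64, 1963.

\bibitem{Zhu}
Y~Zhu.
Modular invariance of characters of vertex operator algebras.
\emph{J. Amer. Math. Soc.}, 9:237--302, 1996.

\bibitem{Li}
H~Li.
Symmetric invariant bilinear forms on vertex operator algebras.
\emph{J. Pure Appl. Algebra}, 96:279--297, 1994.

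\bibitem{Wal}
N~Wallach.
Invariant differential operators on a reductive Lie algebra and Weyl group representations.
\emph{J. Amer. Math. Soc.}, 6:779--816, 1993.

\end{thebibliography}

\end{document}
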